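# The Brin–Sapir dichotomy for geometrically fast groups and for finitely presented groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brin and Sapir conjectured that every group of piecewise linear homeomorphisms of the interval is elementary amenable or contains Thompson's group $F$. We prove this for all geometrically fast groups, with the sharp bound $\varepsilon_0$ on the elementary class. We also prove it for all finitely presented groups, which turn out to be abelian unless they contain $F$. Finally, we disprove three conjectures on the classification of subgroups of $F$. In particular, the finitely generated subgroups of $F$ are not well-quasi-ordered by embeddability.

## 1. Introduction

Let $\mathrm{PL}_+(I)$ be the group of orientation-preserving piecewise linear (PL) homeomorphisms of $I=[0,1]$ with finitely many breakpoints. Call a group *$F$-less* if it contains no copy of Thompson's group $F$.

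Bleak [2] proved that the derived length of a subgroup of $\mathrm{PL}_+(I)$ is the maximal height of a tower of nested orbitals. His closing question, on finitely generated groups without transition chains, was answered in [5]. Beyond solvable groups, the main structural problem is the following.

**Conjecture (Brin [7], Sapir [17]).** Every $F$-less subgroup of $\mathrm{PL}_+(I)$ is elementary amenable.

### Previous results

The *geometrically fast* groups of Bleak, Brin, Kassabov, Moore and Zaremsky [3] are those whose generators satisfy a ping-pong condition, recalled in Section 2. They all embed in $F$. Using special fast generating sets, called *standard*, Bleak, Brin and Moore [4] constructed finitely generated elementary amenable groups $G_\xi\le F$ for $\xi<\varepsilon_0$, whose elementary classes are cofinal in $\varepsilon_0$. Golan [12] identified the groups generated by irreducible fast sets of one-orbital maps.

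Guba and Sapir [13, Corollary 23] showed that one-relator subgroups of $\mathrm{PL}_+(I)$ are abelian. Golan [11] recently determined the finiteness properties of finitely generated closed subgroups of $F$ with finitely many orbits on the dyadic rationals. Those of type $FP_2$ contain $F$.

### New results

**Theorem A.** *A geometrically fast group either contains $F$ or is elementary amenable of class less than $\varepsilon_0$.*

The groups $G_\xi$ show that this bound is sharp.

**Theorem B.** *A subgroup of $\mathrm{PL}_+(I)$ that is finitely presented, or just of type $FP_2$, is abelian or contains $F$. Moreover, if $G\le \mathrm{PL}_+(I)$ is nonabelian and $F$-less, then every group of type $FP_2$ that maps onto $G$ contains a nonabelian free group.*

There is no restriction on slopes or breakpoints. The recent proof that $F$ is nonamenable [16, 15], which we use nowhere else, gives the following.

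**Corollary.** *Amenable geometrically fast groups are elementary amenable. Amenable finitely presented subgroups of $\mathrm{PL}_+(I)$ are abelian.*

It was proposed in [4] that the Brin–Sapir conjecture should follow from a classification of subgroups up to embeddability. Three conjectures were made in that direction.

1. The finitely generated subgroups of $F$ are well-quasi-ordered by embeddability [4, Conjecture 3]. An antichain of size two was known [4, Theorem 4].
2. Every finitely generated subgroup of $F$ is bi-embeddable with a subgroup that has a geometrically fast generating set [3, Section 1].
3. Every finitely generated $F$-less subgroup of $\mathrm{PL}_+(I)$ embeds in some $G_\xi$ with $\xi<\varepsilon_0$ [4, Conjecture 2].

All three are false.

**Theorem C.** *There are finitely generated elementary amenable subgroups $H_2,H_3,\dots$ and $\Gamma$ of $F$ such that:*

1. *$H_m$ embeds in $H_n$ only if $m=n$;*
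2. *no $H_n$ is bi-embeddable with a subgroup of $F$ that has a geometrically fast generating set, finite or infinite;*
3. *$\Gamma$ embeds in no $G_\xi$ with $\xi<\varepsilon_0$.*

The group $\Gamma$ is geometrically fast. So Theorem A cannot be deduced from [4] by embedding fast groups in the $G_\xi$.

We do not settle the Brin–Sapir conjecture in general. It remains open for finitely generated groups that are neither fast nor of type $FP_2$.

The main new ingredient is a termination theorem for a game on words, proved in Section 3. The step that turns a fast set into a move of this game is adapted from the "inflation" of [4]. Theorem B combines the Bieri–Strebel theorem with a count of orbits of breakpoints, as Golan [11] does for closed subgroups. Proposition 5.2 makes that method apply to every $F$-less group.

## 2. Preliminaries

Groups act on the right, $g^h=h^{-1}gh$, and $[g,h]=g^{-1}g^h$. The *support* of a map or group is the set of points it moves. Its *orbitals* are the components of its support. "Near an end" of an orbital always means on the inner side.

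Let $EG_0$ be the class of finite groups and abelian groups. Let $EG_{\alpha+1}$ consist of the extensions and directed unions of groups in $EG_\alpha$, and take unions at limit ordinals. The *elementary class* of a group is the least $\alpha$ for which it lies in $EG_\alpha$. Each $EG_\alpha$ is closed under subgroups and quotients [10].

We use the following published results.

* **(U)** (Brin [6].) If $H\le\mathrm{PL}_+(I)$ has an orbital and an element that is the identity near exactly one end of that orbital, then $H$ contains $F$.
* **(BS1)** (Brin–Squier [8].) $\mathrm{PL}_+(I)$ has no nonabelian free subgroup.
* **(BS2)** (Brin–Squier [9].) An increasing PL homeomorphism of a compact interval with no interior fixed point has cyclic centralizer among the increasing PL homeomorphisms of that interval.
* **(HNN)** (Bieri–Strebel [1].) Let $E$ be of type $FP_2$, let $\chi:E\to\mathbb Z$ be a homomorphism, and let $\chi(t)=1$. Then $E$ is an HNN extension with stable letter $t$ and a finitely generated base contained in $\ker\chi$.

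### Balanced groups

Following [2], call $G\le \mathrm{PL}_+(I)$ *balanced* if no subgroup of $G$ satisfies the hypothesis of (U). Thus $F$-less groups are balanced. Subgroups of balanced groups are balanced, and so are their restrictions to invariant intervals.

**Lemma 2.1.** *Let $G$ be balanced with an orbital $(\alpha,\beta)$. Suppose $g\in G$ has an orbital $(\alpha,q)$ with $q<\beta$. If $h\in G$ is the identity on a neighbourhood of a point of the orbit $qG$, then $h$ is the identity near $\alpha$.*

*Proof.* After conjugating $h$, we may assume it is the identity on a neighbourhood of $q$. Then $(\alpha,q)$ is an orbital of $\langle g,h\rangle$, and balance applies. ∎

### Fast sets

A *bump* is an increasing homeomorphism of $I$ with exactly one orbital. The bumps of a map are its restrictions to its orbitals, extended by the identity.

Let $\gamma$ be a bump with support $(u,v)$. Choose $p<p'$ in $(u,v)$ with $p'=p\gamma^{\pm1}$. The *feet* of $\gamma$, and of $\gamma^{-1}$, are $(u,p)$ and $[p',v)$. The *middle* is $[p,p')$, which is a fundamental domain. The *source* $\sigma(\gamma)$ is the left foot if $\gamma$ moves points to the right, and the right foot otherwise. Thus

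$$(\operatorname{supp}\gamma\setminus\sigma(\gamma))\,\gamma\subseteq\sigma(\gamma^{-1}).\tag{2.1}$$

Let $S$ be a finite set of nontrivial increasing homeomorphisms, each with finitely many orbitals. We call $S$ *(geometrically) fast* if the feet of all the bumps of all its elements can be chosen pairwise disjoint. In particular, no two elements share a bump. A *geometrically fast group* is a group generated by such a set.

Disjointness has two immediate consequences.

* The interior of a foot contains no endpoint of the support of a bump of $S$.
* If one bump of $S$ has support inside that of another, then its support lies in the middle of the other.

Let $W(S)$ be the word obtained by reading the feet from left to right and recording the generator to which each belongs.

By [3, Theorem 1.1], the marked isomorphism type of $\langle S\rangle$ depends only on $W(S)$ and the directions of the bumps. Hence $\langle S\rangle$ embeds in $F$, and any assignment $s\mapsto s^{k_s}$ with $k_s\ge1$ extends to an injective endomorphism [3, Corollaries 1.3 and 1.4].

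The same theorem lets us put $S$ in *PL form*: keep the feet and directions, and make each bump affine on its source and on the rest of its support. Each bump and each inverse bump then has slope $>1$ on its source and slope $<1$ on the rest of its support.

## 3. A game on words

A *position* is a nonempty finite word that begins and ends with the same letter, called its *head*. Write a position with head $a$ as

$$W=a\,w_1\,a\,w_2\cdots a\,w_r\,a,$$

where the words $w_k$ do not contain $a$ and may be empty.

Choose a finite index set $M$. For $i\in M$, let $w_k^{(i)}$ be $w_k$ with each letter $b$ replaced by a new letter $(b,i)$. Let $u_k$ be the concatenation of the words $w_k^{(i)}$, $i\in M$, in any order, which may depend on $k$. A *successor* of $W$ is any position $W'$ obtained from $u_1\cdots u_r$ by deleting some, possibly no, occurrences of letters. Write $\pi(b,i)=b$.

Fix $N$, and consider only positions in which each letter occurs at most $N$ times. This condition passes to successors.

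**Theorem 3.1.** *There is a function $h$ from these positions to ordinals below $\varepsilon_0$ such that $h(W')<h(W)$ whenever $W'$ is a successor of $W$.*

The head must occur at both ends. Otherwise the same copying rule would let the pattern $abab$ reproduce itself forever.

The game resembles the hydra game of Kirby and Paris, but a word carries no given tree structure. We obtain one by grouping letters according to the cost of separating them, as in the theory of minimum cuts.

### Costs and classes

For a set $P$ of letters of $W$, let $r(P)$ be the number of maximal runs of consecutive entries of $W$ that lie in $P$. Define the *cost* of $P$ by

$$c(P)=\begin{cases}r(P)&\text{if the head is not in }P,\\ r(P)-1&\text{if the head is in }P.\end{cases}$$

Runs of $P$ alternate with runs of its complement, and the head occurs at both ends. So $P$ and its complement have the same cost.

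Suppose $P$ does not contain the head, and $W'$ is a successor of $W$. The *copy* $P^{(i)}$ is the set of letters $(b,i)$ of $W'$ with $b\in P$. Each run of $P$ lies inside one $w_k$, and deletion creates no new runs. Hence

$$r(P^{(i)})\le r(P).\tag{3.1}$$

Write $b\sim_j b'$ if no set of cost less than $j$ contains exactly one of $b,b'$. This is an equivalence relation, whose classes we call *$j$-classes*. A set of cost less than $j$ that meets a $j$-class contains it. All the letters form a single $1$-class, and the $(N+1)$-classes are singletons.

**Lemma 3.2.** *Let $K'$ be a $j$-class of a successor of $W$. Then $\pi(K')$ lies in one $j$-class $K$ of $W$. If the head of $W$ is not in $K$, then $\pi$ is injective on $K'$.*

*Proof.* Suppose $P$ has cost less than $j$, omits the head, and meets $\pi(K')$. Some copy $P^{(i)}$ meets $K'$. By (3.1) it has cost less than $j$, so $K'\subseteq P^{(i)}$.

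Since cost is invariant under complementation, no set of cost less than $j$ separates two letters of $\pi(K')$. For the second assertion, take $P$ to separate $K$ from the head, and note that $\pi$ is injective on $P^{(i)}$. ∎

### Proof of Theorem 3.1

A *$j$-position* is a pair $(W,E)$, where $E$ is a possibly empty subset of a $j$-class of the position $W$. A *$j$-move* $(W,E)\to(W',E')$ between $j$-positions must satisfy three conditions:

* $W'$ is a successor of $W$;
* $\pi(E')\subseteq E$;
* if the head of $W$ is not in $E$, then $\pi$ is injective on $E'$.

The move is a *hit* if the head of $W$ is in $E$.

An ordinal $\alpha$ is a *$j$-bound* for $(W,E)$ if the finite sequences of $j$-moves starting at $(W,E)$ can be labelled by ordinals $\le\alpha$ so that adding a move never increases the label, and adding a hit strictly decreases it. Let $h_j(W,E)$ be the least $j$-bound, if there is one. Then $h_j$ does not increase under $j$-moves, and it strictly decreases under hits.

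Put $\tau_{N+1}=2$ and $\tau_j=\omega^{\tau_{j+1}}$. We prove by downward induction on $j$ that $h_j$ is always defined and less than $\tau_j$. This proves the theorem: take $h(W)=h_1(W,\text{all letters})$. Every passage to a successor is then a hit, and $\tau_1<\varepsilon_0$.

For $j=N+1$, the set $E$ has at most one element. The head has no copies, so $E$ is empty after a hit. Thus $1$ is a bound.

Now assume the assertion for $j+1$. For a letter $b$ of $W$ with $(j+1)$-class $[b]$, put $\rho(b)=h_{j+1}(W,[b])$. By Lemma 3.2, every letter $b'$ of a successor satisfies

$$\rho(b')\le\rho(\pi b'),\quad\text{strictly if }\pi b'\sim_{j+1}\text{the head of }W.\tag{3.2}$$

Using the natural (commutative) sum of ordinals, define

$$\Omega(E)=\bigoplus_{b\in E}\omega^{\rho(b)}<\tau_j .$$

We show by induction on $\Omega(E)$ that **$\Omega(E)$ is a $j$-bound for $(W,E)$.**

Use the label $\Omega(E)$ until the first hit. By injectivity and (3.2), moves that are not hits do not increase $\Omega$. Let the first hit be $(W_0,E_0)\to(W_1,E_1)$, and denote the later $j$-positions by $(W_k,E_k)$. Thus $\Omega(E_0)\le\Omega(E)$.

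Let $a\in E_0$ be the head of $W_0$, and put

$$L_0=E_0\cap[a],\qquad R_0=E_0\setminus L_0,\qquad \beta=\Omega(R_0).$$

Let $L_k$ and $R_k$ be the sets of letters of $E_k$ that project to $L_0$ and $R_0$ under $\pi^k$. By (3.2) we have $\Omega(L_1)<\omega^{\rho(a)}\le\Omega(L_0)$. Therefore

$$\beta+\Omega(L_1)<\beta+\Omega(L_0)\le\Omega(E).\tag{3.3}$$

Each $b\in R_0$ satisfies $b\not\sim_{j+1}a$. So we can choose a set $P_b$ with $b\in P_b$, $a\notin P_b$ and $r(P_b)\le j$. This set is disjoint from $L_0$. For $b'\in R_k$ with $\pi^kb'=b$, let $P_{b'}$ consist of the letters of $W_k$ that project into $P_b$ and have received the same $k$ indices as $b'$.

Let $m\ge1$ be the first time, if any, at which the head of $W_m$ lies in $P_{b'}$ for some $b'\in R_m$. If there is no such time, put $m=\infty$. Whether $m\le k$ depends only on the sequence up to time $k$.

*Times $1\le k<m$.* The head of $W_k$ is not in $R_k$, so it is in $E_k$ exactly when it is in $L_k$. Hence $(W_k,L_k)\to(W_{k+1},L_{k+1})$ is a $j$-move, and it is a hit exactly when the original move is. Since $\Omega(L_1)<\Omega(E)$, induction gives labels $\lambda_k\le\Omega(L_1)$ for this auxiliary sequence. At time $k$, label the original sequence by $\beta+\lambda_k$.

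*Times $k\ge m$.* Choose $b'\in R_m$ such that $P_{b'}$ contains the head of $W_m$. None of the earlier sets from which $P_{b'}$ was copied contained a head, so (3.1) gives $r(P_{b'})\le j$. Since $P_{b'}$ does contain the head,

$$c(P_{b'})\le j-1.$$

The set $E_m$ lies in a $j$-class and meets $P_{b'}$. Therefore $E_m\subseteq P_{b'}$. So $\pi^m$ maps $E_m$ injectively into $E_0\cap P_b\subseteq R_0$, which gives $\Omega(E_m)\le\beta<\Omega(E)$. From time $m$ on, use the labels $\le\beta$ that induction provides for $(W_m,E_m)$.

It remains to check the transitions. The first hit strictly lowers the label by (3.3). If $1<m<\infty$, the move into time $m$ does not increase the label. If that move is a hit, then $\lambda_{m-1}>\lambda_m\ge0$, so the label strictly decreases. This completes both inductions. ∎

## 4. Proof of Theorem A

Let $S$ be a fast set of PL maps. Two of its bumps *cross* if their supports meet and neither contains the other. This defines the *crossing graph*. For a component $C$ of this graph, obtain the fast set $S_C$ by deleting all bumps outside $C$ from the generators, and discarding generators that become trivial.

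**Lemma 4.1.**

1. *If every $\langle S_C\rangle$ lies in $EG_\alpha$, then $\langle S\rangle$ has class less than $\alpha+\omega^2$.*
2. *If $\langle S\rangle$ is balanced, then so is every $\langle S_C\rangle$.*

*Proof.* We use induction on the number of components. Suppose the support of a bump $\gamma$ contains that of a bump $\delta$ from another component. A bump that crosses $\delta$ meets $\operatorname{supp}\gamma$, does not cross $\gamma$, and cannot contain $\operatorname{supp}\gamma$. So it too is supported inside $\operatorname{supp}\gamma$. Hence the whole component of $\delta$ is supported in the middle of $\gamma$.

Choose a component $C$ whose support, an interval $J$, is minimal under inclusion. Let $S'$ be obtained from $S$ by deleting the bumps in $C$. By the previous paragraph, each bump of $S'$ either has support disjoint from $J$ or contains $J$ in its middle. In particular, $J$ meets no foot of $S'$.

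The ping-pong argument of [3] now shows:

$(*)$ *An element of $\langle S'\rangle$ either fixes $J$ pointwise or moves $J$ off itself.*

Indeed, take a shortest word $\gamma_1\cdots\gamma_\ell$ in the bumps of $S'$ and their inverses that agrees with the element on $J$. We claim that $J\gamma_1\cdots\gamma_i\subseteq\sigma(\gamma_i^{-1})$ for $i\ge1$. By induction, the preceding image is $J$ or lies in the interior of the foot $\sigma(\gamma_{i-1}^{-1})$. So it is inside $\operatorname{supp}\gamma_i$ or disjoint from it. By minimality it is inside, and $\gamma_i\ne\gamma_{i-1}^{-1}$. It therefore misses $\sigma(\gamma_i)$, and (2.1) applies. This proves $(*)$.

By $(*)$, the conjugates of $\langle S_C\rangle$ under $\langle S'\rangle$ generate a direct sum $D$ of copies of $\langle S_C\rangle$, supported on the disjoint translates of $J$. Moreover $\langle S\rangle\le D\langle S'\rangle$. A direct sum of groups in $EG_\alpha$ lies in $EG_{\alpha+\omega+1}$, so (1) follows by induction.

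For (2), a generator with a bump in $C$ has no bump outside $C$ whose support contains $J$. Such generators therefore preserve $J$, and they restrict on $J$ to $S_C$. So $\langle S_C\rangle$ is balanced. By induction it now suffices to show that $\langle S'\rangle$ is balanced.

Let $(u,v)$ be an orbital of a subgroup $L'\le\langle S'\rangle$, and put $L=\langle S\rangle\cap DL'$. Each $g'\in L'$ has a lift $g\in L\cap Dg'$. Let $X$ be the complement of the union of the translates of $J$. Then $g$ and $g'$ agree on $X$, and they permute the translates in the same way.

By $(*)$, a translate of $J$ that $L'$ preserves is fixed pointwise by $L'$, and so is disjoint from $(u,v)$. This has two consequences. First, $L$ has no fixed point in $(u,v)$. Second, no translate contains an interval $(u,u+\epsilon)$ or $(v-\epsilon,v)$, so $X$ accumulates at both ends of $(u,v)$ from inside.

Since $g$ and $g'$ are PL and agree on $X$, they agree near both ends. Thus $(u,v)$ is an orbital of $L$, and the balance condition for $g$ gives that for $g'$. ∎

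**Lemma 4.2.** *Let $a\in S$, and suppose every foot of every other generator lies in the middle of a bump of $a$. For finite $M\subseteq\mathbb Z$, put*

$$S^M=\{b^{a^i}: b\in S\setminus\{a\},\ i\in M\}.$$

*Then $S^M$ is fast, and $W(S^M)$ arises from $W(S)$ by the copying operation of Section 3. The directed union of the groups $\langle S^M\rangle$ is normal in $\langle S\rangle$, with cyclic quotient.*

*Proof.* Give $b^{a^i}$ the images under $a^i$ of the feet of $b$. The middle of each bump of $a$ is a fundamental domain. Its translates are therefore disjoint intervals, each containing a copy of the same list of feet. The union of the $\langle S^M\rangle$ is the normal closure of $S\setminus\{a\}$. ∎

**Lemma 4.3.** *Suppose $\langle S\rangle$ is balanced and the crossing graph is connected. Then $W(S)$ is a position, and its head $a$ satisfies the hypothesis of Lemma 4.2.*

*Proof.* The group has a single orbital $(\alpha,\beta)$. The generator $a$ that owns the first foot is nontrivial near $\alpha$. By balance it is nontrivial near $\beta$, so it also owns the last foot.

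We may assume there are at least two bumps. The first bump of $a$ has support $(\alpha,q)$ and crosses another bump, whose support contains $q$. Let $O=q\langle S\rangle$.

If $O$ meets the support of a bump, then powers of the corresponding generator show that $O$ accumulates at both ends of that support. So $O$ meets the interiors of both its feet, and the support of every bump that crosses it. By connectedness, $O$ meets the interior of every foot.

By Lemma 2.1, $a$ is not the identity on any foot. Hence a foot of another generator meets $\operatorname{supp}a$. It is an interval disjoint from the feet of $a$, so it lies in the middle of a bump of $a$. ∎

*Proof of Theorem A.* Put the generating set of an $F$-less fast group in PL form. The group is then balanced. Let $N$ bound the number of feet of each generator, and take $h$ from Theorem 3.1.

We claim that if $S$ is a fast PL set with at most $N$ feet per generator, with connected crossing graph and $\langle S\rangle$ balanced, then

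$$\langle S\rangle\in EG_{\omega^2\cdot\eta+2},\qquad\text{where }\eta=h(W(S)).$$

We use induction on $\eta$. If $S$ has one element, the group is cyclic. Otherwise, form the sets $S^M$, for nonempty $M$, using Lemmas 4.3 and 4.2.

For each component $C$ of the crossing graph of $S^M$, the group $\langle (S^M)_C\rangle$ is balanced by Lemma 4.1. The word $W((S^M)_C)$ is a position by Lemma 4.3, and hence a successor of $W(S)$. By induction, all these finitely many groups lie in $EG_{\omega^2\cdot\eta'+2}$ for some $\eta'<\eta$.

By Lemma 4.1, $\langle S^M\rangle\in EG_{\omega^2\cdot\eta}$. A directed union and a cyclic extension now give the claim.

Since $\eta<\varepsilon_0$, a final application of Lemma 4.1 proves the theorem. ∎

## 5. Proof of Theorem B

The first lemma is essentially due to Bleak; see the introduction of [14]. We include a proof.

**Lemma 5.1.** *Let $H$ be finitely generated and balanced, with an orbital $(\alpha,\beta)$. Then the homomorphism $\lambda(h)=\log h'(\alpha^+)$ has infinite cyclic image.*

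*Proof.* Restrict $H$ to $(\alpha,\beta)$. Some generator $a$ has $\lambda(a)\ne0$. If $H$ is abelian, it preserves the first orbital of $a$, which must therefore be $(\alpha,\beta)$. Then (BS2) applies.

Suppose $H$ is nonabelian and $\lambda(H)$ is not cyclic. Choose $f,g$ with $\lambda(f)>0>\lambda(g)$ and $\lambda(f)/\lambda(g)$ irrational. Both are affine on some interval $(\alpha,\alpha+\epsilon)$.

Put $h_0=1$. Let $h_{k+1}=h_kf$ if $\lambda(h_k)\le0$, and $h_{k+1}=h_kg$ otherwise. The numbers $\lambda(h_k)$ form an orbit of an irrational rotation of $(\lambda(g),\lambda(f)]$, so they are dense in that interval. Every $h_k$ is affine on $U=(\alpha,\alpha+\epsilon e^{-\lambda(f)})$.

A nontrivial commutator $c$ is the identity near $\alpha$ and $\beta$. After conjugating, we may assume the closure of its support lies in $U$. Let $[u,u']$ be the first component of this closure.

Take $h=h_k$ with $\lambda(h)>0$ very small. Then $c^h$ moves each of the finitely many fixed points of $c$ in $(u,u']$, and it moves every point of $[u',u'h)$. Also $c$ is the identity on a neighbourhood of $u'h$. Hence $(u,u'h)$ is an orbital of $\langle c,c^h\rangle$, and $c$ is the identity near exactly one of its ends. This contradicts balance. ∎

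For the next proposition, let $G$ be finitely generated, nonabelian and balanced, with a single orbital $(\alpha,\beta)$. Rescale $\lambda$ to an epimorphism $\chi:G\to\mathbb Z$. Its kernel $K$ is nontrivial, and consists of the elements that are the identity near both ends.

**Proposition 5.2.** *There are $c\in K$ and an interval $D=[u,v]\subset(\alpha,\beta)$, possibly a single point, such that:*

1. *$c$ is the identity immediately to the left of $u$, and has an orbital with left end $v$;*
2. *if $h\in G$ and $Dh\cap D\ne\emptyset$, then $h\in K$.*

*Proof.* If no element of $G\setminus K$ has a fixed point in $(\alpha,\beta)$, take any nontrivial $c\in K$ and put $u=v=\inf\operatorname{supp}c$.

Otherwise some $g\notin K$ has an orbital $(\alpha,q)$ with $q<\beta$. Put $O=qG$. The infimum of $O$ is fixed by $G$, so it equals $\alpha$. Thus $O$ meets $(\alpha,q)$, and powers of $g$ show that $O$ accumulates at $q$ from the left. Hence every point of $O$ is a limit of smaller points of $O$.

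Some $c\in K$ moves $q$. Otherwise the stabilizer of $q$ would contain the finite-index subgroup $K\langle g\rangle$, and $O$ would be finite. Let $v$ be the left end of the leftmost orbital of $c$ that meets $O$. Then $v>\alpha$, and $O$ accumulates at $v$ from the right. Put

$$u=\sup\,(O\cap(\alpha,v]).$$

The element $c$ fixes $O\cap(\alpha,v]$ pointwise. This set accumulates at $u$ from the left, whether or not $u\in O$. Since $c$ is PL, (1) follows.

Every $x\in D$ satisfies $v=\inf(O\cap(x,\beta))$. So if $Dh\cap D\neq\emptyset$, then $vh=v$. In that case $\langle c,h\rangle$ has an orbital with left end $v$, where $c$ has slope different from $1$.

By Lemma 5.1, some element $h^mc^n$ with $m\ne0$ is the identity on an interval $(v,v+\epsilon)$. This interval meets $O$, so Lemma 2.1 gives $h^mc^n\in K$. Therefore $\chi(h)=0$. ∎

*Proof of Theorem B.* By (BS1), it suffices to prove the second assertion. Suppose $E$ is of type $FP_2$, has no nonabelian free subgroup, and maps onto a nonabelian $F$-less group $G\le\mathrm{PL}_+(I)$. Replace $G$ by its restriction to an orbital on which it is nonabelian. This is a finitely generated balanced quotient of $E$. Take $\chi,K,c,D$ as above.

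Apply (HNN) to the composite $E\to G\to\mathbb Z$. An HNN extension in which both associated subgroups are proper contains a nonabelian free group, so this extension is ascending. Passing to $G$, we obtain a finitely generated subgroup $L\le K$ and an element $t$ with $\chi(t)=\pm1$ such that

$$L^t\le L,\qquad K=\bigcup_{n\ge0}L^{t^{-n}}.$$

Hence $c^{t^n}\in L$ for all large $n$. By Proposition 5.2(1), $c^{t^n}$ has a breakpoint $x_n\in Dt^n$.

By the chain rule, every breakpoint of an element of $L$ lies in the $L$-orbit of a breakpoint of a generator. There are finitely many such orbits. So $x_n\ell=x_m$ for some $n\ne m$ and some $\ell\in L$. Then $Dt^n\ell t^{-m}$ meets $D$, although $\chi(t^n\ell t^{-m})\ne0$. This contradicts Proposition 5.2(2). ∎

## 6. Proof of Theorem C

Call a homeomorphism *connected* if the closure of its support is an interval. All three parts use the following lemma.

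**Lemma 6.1.** *Let $S$ be fast. Suppose $a\in S$ is connected, and the closure $[\alpha,\beta]$ of its support contains the supports of all the generators. Let $\chi:\langle S\rangle\to\mathbb Z$ be the exponent sum of $a$. If $g$ and $h$ commute, $\chi(g)\neq0$ and $\chi(h)=0$, then $h=1$.*

*Proof.* The map $\chi$ is well defined because only $a$ has a nontrivial germ at $\alpha$. The statement is algebraic, so we may put $S$ in PL form.

We first show that an element $f$ with $\chi(f)\ne0$ cannot be the identity on an open subinterval of $(\alpha,\beta)$. Suppose it is. Choose $x$ in that interval whose orbit under the group generated by the bumps avoids all endpoints of feet. Only countably many points are excluded.

Write $f$ as a word in $S$, and expand it as a word in bumps. Follow the trajectory of $x$, and delete each bump that fixes the current point. Each occurrence of $a^{\pm1}$ leaves exactly one bump. So the bumps of $a$ have total exponent $\chi(f)\neq 0$ in the remaining word.

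Reduce this word cyclically, moving the base point accordingly. We obtain a nonempty cyclically reduced word $\gamma_1\cdots\gamma_\ell$ and points $x_i=x_{i-1}\gamma_i\ne x_{i-1}$ with $x_\ell=x_0$. The product of the slopes $\gamma_i'(x_{i-1})$ is $f'(x)=1$.

If $x_{i-1}\notin\sigma(\gamma_i)$, then $x_i\in\sigma(\gamma_i^{-1})$ by (2.1), and so $x_i\notin\sigma(\gamma_{i+1})$. Reading indices cyclically, either every $x_{i-1}$ lies in $\sigma(\gamma_i)$ or none does. The slopes are then all greater than $1$ or all less than $1$, a contradiction.

It follows that $g$ has only finitely many fixed points in $[\alpha,\beta]$. The element $h$ preserves each orbital of $g$. On such an orbital, (BS2) gives $h^m=g^n$ for some $m\ne0$. Applying the first part to $h^mg^{-n}$ gives $n=0$. So $h$ is the identity on every orbital of $g$, and $h=1$. ∎

### The groups $H_n$

Let $B=\langle a,b\rangle$ be the Brin–Navas group (see [7, 4]). It is fast, with word $abaaba$. The map $a$ has orbitals $(0,\frac12)$ and $(\frac12,1)$, and it moves points away from $\frac12$. The map $b$ is a bump.

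Put $b_i=b^{a^i}$. The supports of the $b_i$ increase to $(0,1)$, and each lies in the middle of the next. The kernel $K$ of the exponent sum $\chi$ of $a$ is generated by the $b_i$.

Any finite number of the $b_i$ generate an iterated permutational wreath product of copies of $\mathbb Z$, as in the proof of Lemma 4.1. So $K$ is locally solvable, and $B$ is elementary amenable. The $b_i$ form an infinite tower, so $K$ is not solvable [2].

Let $\chi_i$ denote $\chi$ applied to the $i$th coordinate of $B^4$. For $n\ge2$, define

$$H_n=\{g\in B^4:\ \chi_3(g)=\chi_1(g)+\chi_2(g),\quad \chi_4(g)=\chi_1(g)+n\chi_2(g)\}.$$

This group is generated by $(a,1,a,a)$, $(1,a,a,a^n)$ and the four coordinate copies of $b$. It is elementary amenable. It embeds in $F$ because $B^4$ is fast.

**Lemma 6.2.** *If $\varphi:H_m\to H_n$ is an embedding, then there are a permutation $\kappa$ of $\{1,2,3,4\}$ and nonzero integers $c_i$ with $\chi_{\kappa(i)}\circ\varphi=c_i\chi_i$.*

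*Proof.* Let $K_i\le H_m$ be the copy of $K$ in coordinate $i$. It is not solvable. So there is a coordinate $\kappa(i)$ for which the corresponding component $\psi:H_m\to B$ of $\varphi$ has $\psi(K_i)$ nonsolvable. Since $H_m$ is finitely generated and $K$ is locally solvable, $\chi\circ\psi\ne0$.

Choose a commutator $z$ of elements of $K_i$ with $\psi(z)\ne1$. Suppose $\chi_i(g)=0$. The $i$th coordinate of $g$ then has support with compact closure in $(0,1)$. Conjugating $z$ by $b_\ell$ in coordinate $i$, with $\ell$ large, gives a commutator $z'$ that commutes with $g$.

Now $\psi(z')$ is a nontrivial element of $K$ that commutes with $\psi(g)$. By Lemma 6.1, $\chi(\psi(g))=0$. Hence $\chi\circ\psi$ is a nonzero multiple of $\chi_i$. The $\chi_i$ are pairwise nonproportional on $H_m$, so $\kappa$ is injective. ∎

*Proof of C(1).* On $H_n$, the four characters span a two-dimensional rational vector space. They determine the points $0,\infty,1,n$ of its projective line. By Lemma 6.2, an embedding $H_m\to H_n$ induces a projective equivalence between $\{0,\infty,1,n\}$ and $\{0,\infty,1,m\}$.

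Over all orderings, the cross-ratios of the first set are

$$n,\quad \frac1n,\quad 1-n,\quad \frac1{1-n},\quad \frac n{n-1},\quad \frac{n-1}n .$$

The largest of these is $n$. Hence $m=n$. ∎

*Proof of C(2).* Suppose $X\subset F$ is a fast set, possibly infinite, and there are embeddings $\varphi:H_n\to\langle X\rangle$ and $\theta:\langle X\rangle\to H_n$. Put $\psi_j=\chi_j\circ\theta$. For positive integers $k=(k_s)_{s\in X}$, the assignment $s\mapsto s^{k_s}$ defines an injective endomorphism $\mu_k$, since it does so for every finite subset of $X$.

Choose $g_1,g_2\in H_n$ on which $(\chi_1,\chi_2)$ takes the values $(1,0)$ and $(0,1)$. Fix words in $X$ for $\varphi(g_1)$ and $\varphi(g_2)$. Let $e_s\in\mathbb Z^2$ record the exponent sums of $s$ in these two words. Only finitely many $e_s$ are nonzero.

The values of $\chi_j\circ\theta\circ\mu_k\circ\varphi$ on $g_1,g_2$ form the vector

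$$V_j(k)=\sum_s k_s\psi_j(s)e_s .$$

By Lemma 6.2, for each $k$ the four vectors $V_j(k)$ are nonzero and lie, one on each, on four fixed distinct lines.

Finitely many proper linear subspaces cannot cover all positive integer vectors. So each linear map $V_j$ has image in a single line $\ell_j$, and these lines are distinct. In particular, $e_s\in\ell_j$ whenever $\psi_j(s)\ne0$.

Since $V_1\ne0$, some $s$ has $\psi_1(s)\ne0$ and $e_s\ne0$. For this $s$ we must have $\psi_2(s)=\psi_3(s)=0$. This contradicts $\psi_3=\psi_1+\psi_2$. ∎

### The group $\Gamma$

In the definition of $B$, open the fixed point $\frac12$ of $a$ into an interval of fixed points, and put a bump $x$ inside that interval. Let $\Gamma=\langle a,b,x\rangle$. This group is fast, with word $abaxxaba$, so it embeds in $F$. It is elementary amenable by Lemma 4.1(1). Put

$$y=[b,b^a],\qquad z=[[x,b],y].$$

The element $y$ is the product of $b^{-1}$ and a conjugate of $b$ whose support is disjoint from that of $b$. Likewise $x$ and $x^b$ have disjoint supports, as do $a$ and $x$. Hence

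$$[a,x]=1,\qquad [x,[x,b]]=1,\qquad [b,y]=1.\tag{6.1}$$

Let $J=\operatorname{supp}x$. Then $[x,b]$ has support $J\cup Jb$, and $y$ carries this set to $Jb^{-1}\cup J$. So $z\ne1$.

Each $G_\xi$ is elementary amenable, hence $F$-less. By its definition in [4, Section 2], it is generated by a fast set of connected maps. So the following proposition proves C(3).

**Proposition 6.3.** *Let $S$ be a fast set of connected maps that generates an $F$-less group. Then every homomorphism $\varphi:\Gamma\to\langle S\rangle$ sends $z$ to $1$.*

*Proof.* Choose words in $S$ for $\varphi(a),\varphi(b),\varphi(x)$. We use induction on their total length, over all such $S$. Length zero is trivial. We may assume that $S$ is in PL form and that every generator occurs in the words.

For $s\in S$, let $U_s$ be the interior of the closure of its support. The group $\langle S\rangle$ is a direct product indexed by the components of $\bigcup U_s$. Projecting to a factor does not lengthen the words. So we may assume that $\bigcup U_s$ is a single interval $(\alpha,\beta)$.

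Let $s$ own the first foot, so that $U_s=(\alpha,\beta')$. We claim that $\beta'=\beta$. Otherwise $\beta'\in U_{s'}$ for some other generator $s'$. This generator must move $\beta'$, or it would have a foot ending at $\beta'$ that overlaps the last foot of $s$. So $\beta'$ lies in an orbital of $\langle S\rangle$. The map $s$ is nontrivial near the left end of that orbital and is the identity near its right end. This contradicts (U), and the claim follows.

Thus Lemmas 4.2 and 6.1 apply with $s$ as the distinguished generator. Let $\chi$ be the exponent sum of $s$.

Suppose $\chi\circ\varphi=0$. Then the three words can be rewritten in some $S^M$, by absorbing the occurrences of $s^{\pm1}$ into conjugates of the other letters. This lowers the total length. The set $S^M$ is again a fast set of connected maps generating an $F$-less group, so induction applies.

Suppose $\chi\circ\varphi\ne0$. We apply Lemma 6.1 to the relations (6.1).

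* If $\chi(\varphi(x))\ne0$, then $\varphi([x,b])=1$.
* If $\chi(\varphi(b))\neq0$, then $\varphi(y)=1$.
* Otherwise $\chi(\varphi(a))\ne0$ and $\chi(\varphi(x))=0$, so $\varphi(x)=1$.

In every case $\varphi(z)=1$. ∎
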